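# Logarithmically enhanced melting of a mixed domain wall in the Heisenberg chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the isotropic Heisenberg spin-1/2 chain, a weak magnetisation step spreads with exponent 2/3. This is now proved in linear response, but the behaviour at a fixed polarisation $0<\mu<1$ has remained open. We prove that for every such $\mu$ the magnetisation lost by the wall is at most of order $\sqrt{t\ln t}$, and at least of that order on time average. The wall therefore melts with exponent 1/2, but faster than diffusively. The magnetisation transferred across a fixed bond obeys the same lower bound and is $O(t^{3/4}\ln^{1/4}t)$. No hydrodynamic assumption or string hypothesis is used.

## Introduction

Joining two oppositely magnetised halves is a standard probe of spin transport. Ljubotina, Žnidarič and Prosen [1] simulated this quench for mixed states of polarisation $\pm\mu$. At the isotropic point they found a transferred magnetisation $\Delta s\sim t^\alpha$, with $\alpha\approx2/3$ at small $\mu$ and $\alpha\approx3/5$ near $\mu=1$. Intermediate $\mu$ was the hardest regime to simulate.

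The limit $\mu\to0$ is by now much better understood [2,3]. Takasan [4] proved that the second moment of the equilibrium spin correlator grows as $t^{4/3+o(1)}$, and lists independent derivations. His theorem concerns linear response, whereas experiments work at finite $\mu$ [5].

At finite $\mu$ we know of only heuristic and numerical results. Kinetic arguments end the $t^{2/3}$ regime at $t\sim\mu^{-3}$ [6], and in the easy-axis chain the wall is predicted to perform a random walk [7]. This suggests ordinary diffusion at late times. For the pure wall $\mu=1$, on the other hand, numerics and the classical Landau–Lifshitz equation indicate logarithmic corrections [8–10].

Here we show that a logarithmic correction is present at every $0<\mu<1$, and we determine its power. We use the auxiliary-spin charges of Ref. [11], with a large auxiliary spin as suggested by the giant-soliton picture [12]. Products of charges were used for transport bounds in Ref. [13]. The closest work is Ref. [4], which combines such charge densities with the magnetisation in equilibrium, and which also contains a continuity equation of the type (5). Our local-equilibrium estimate is a form of the relative entropy method [14]. The new ingredients are a nonlinear operator identity, useful far from equilibrium, and an argument with $\sim\ln t$ auxiliary spins.

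## Results

**The setup.–** We take the infinite chain with

$$H=\sum_x\mathbf s_x\cdot\mathbf s_{x+1},\qquad \rho(0)=\bigotimes_{x\le0}\frac{1+\mu\sigma^z_x}{2}\otimes\bigotimes_{x>0}\frac{1-\mu\sigma^z_x}{2}.$$

The current is $j_x=(\mathbf s_x\times\mathbf s_{x+1})^z$, and the observable of Ref. [1] is $\Delta s(t)=\int_0^t\langle j_0\rangle_\tau\,d\tau$.

Define a height function by $h_0=0$ and $h_x-h_{x-1}=s^z_x$. Its graph is a tent whose summit marks the wall. We split

$$\Delta s(t)=m(t)+\Big\langle\max_{|x|\le t}h_x\Big\rangle_t .\tag{1}$$

The *melted magnetisation* $m(t)$ is the transfer measured with the cut placed at the summit, wherever it is found. The second term is nonnegative and at most half the mean distance of the summit from the origin.

**Scaling exponents.–**

**Theorem.** *Fix $0<\mu<1$. There are $c,C>0$ such that, for all sufficiently large $t$,*

$$m(t)\le C\sqrt{t\ln t},\qquad \frac1t\int_0^t m(\tau)\,d\tau\ge c\sqrt{t\ln t},\tag{2}$$

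$$\Delta s(t)\le C\,t^{3/4}(\ln t)^{1/4},\qquad \frac1t\int_0^t\Delta s(\tau)\,d\tau\ge c\sqrt{t\ln t}.\tag{3}$$

In particular, $\Delta s(t)=O(\sqrt t)$ is false for every $0<\mu<1$. By (2), both $m(\tau)$ and $\Delta s(\tau)$ exceed $\frac c2\sqrt{t\ln t}$ for a fixed positive fraction of the times $\tau\le t$.

**Origin of the logarithm.–** The following picture guides the proof. An auxiliary spin of size $r$ sent through the chain aligns with the local magnetisation. After crossing the wall it points the wrong way, and needs about $r\ln r$ sites to turn over. This misaligned stretch carries a conserved charge and drifts with speed of order $1/r$. By time $t\sim r^2\ln r$ it has passed through the wall, so auxiliary spins must turn over *before* they reach it. Each one that does so takes up magnetisation of order $r$, and the argument applies to $\sim\ln r$ of them at once. The total is $r\ln r\sim\sqrt{t\ln t}$.

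## Discussion

The theorem fixes the melting law, including its logarithm, for every partially polarised wall. An asymptotic exponent such as $3/5$ or $2/3$ for $\Delta s$ at fixed $\mu$ could come only from anomalous wandering of the wall as a whole.

We do not control this wandering sharply, so the two bounds in (3) do not match. If the summit moves diffusively, as predicted in the easy-axis case [7], then (1) and (2) give $\Delta s=O(\sqrt{t\ln t})$. We have not proved this. Our lower bounds are time averages, and the constants are not uniform as $\mu\to0$ or $1$.

## Methods

Constants $c,C$ depend only on $\mu$ unless a subscript says otherwise. Put $\tanh(\beta/2)=\mu$. We work on sites $o\le x\le n$, where $o=1-n$ and $n=\lceil C_0t\rceil$.

**Carriers.–** A *carrier* is an auxiliary spin $\mathbf S$ of size $r-\frac12$. Write $d=r-\frac12-S^z\ge0$. The operator $\Gamma_x=2\mathbf S\cdot\mathbf s_x+\frac12$ satisfies $\Gamma_x^2=r^2$. Define

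$$p_x=\frac{\Gamma_x}{2r},\qquad q_x=\tfrac12-p_x,\qquad R_x=\frac{u+i\Gamma_x}{u+ir}=e^{i\theta(u)q_x}.$$

Here $q_x$ is a projector, $\theta'=2r/(u^2+r^2)$, and the unitary $R_x$ conserves $\mathbf S+\mathbf s_x$.

Let $P$ swap two sites, so that $\mathbf s_1\cdot\mathbf s_2=P/2-1/4$. From $[P,\mathbf s_1]=2i\,\mathbf s_1\times\mathbf s_2=(\mathbf s_2-\mathbf s_1)P$ we get $[P,(u+i\Gamma_2)(u+i\Gamma_1)]=\Gamma_1-\Gamma_2$. This is Sutherland's relation [15], equivalently

$$R_2^\dagger(P-\theta'q_2)R_2=R_1(P-\theta'q_1)R_1^\dagger.\tag{4}$$

We set $u=-r$, where $\theta'=1/r$ and $\theta''/2\theta'=1/2r$.

Let $U_x=R_x\cdots R_o$. Induction using (4) shows that $U_x(H-q_o/2r)U_x^\dagger$ equals $H$ with $\frac12P_{x,x+1}$ replaced by $\frac12R_x(P_{x,x+1}-q_x/r)R_x^\dagger$. For $x=n$ it equals $H-q_n/2r$.

We attach $K$ carriers, with $K\le\ln n\le r\le\sqrt n$, and evolve with $H+B_1$, where

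$$B_i=-q_{i,o}/2r+R_{i,o}^\dagger B_{i+1}R_{i,o},\qquad B_{K+1}=0.$$

Write $D=i[H+B_1,\,\cdot\,]$, and define

$$Y_x=\sum_iS_i^z+\sum_{y\le x}s_y^z-\sum_{y>x}s^z_y,\qquad Y^*=\max_xY_x,\qquad \omega^{(x)}=e^{\beta Y_x}/Z.$$

The normalisation $Z$ does not depend on $x$, and $M=Y_n$ is conserved. The initial state is $\omega^{(0)}$, and $\bar Y=\mathrm{tr}\,\omega^{(0)}Y_0=\mu n+O(Kr)$. Since $\|B_1\|\le1$, the Lieb–Robinson bound [16] with $C_0$ large gives, uniformly in $\tau\le t$,

$$2\Delta s(\tau)=\bar Y-\langle Y_0\rangle_\tau+o(1),\qquad 2m(\tau)=\bar Y-\Big\langle\max_{|x|\le\tau}Y_x\Big\rangle_\tau+o(1).$$

*Frame $i$* is obtained by passing carriers $1,\dots,i-1$ through the whole chain. In this frame the Hamiltonian is $H+B_i$ plus a rotation-invariant term on site $n$ and those carriers. The heights in frame $i$ are $Y^{(i)}_x=Y_x-2\sum_{j<i}S_j^z$. If $O_x$ acts on carrier $i$ and sites $x,x+1$, we write $\hat O_x=U_{x-1}^\dagger O_xU_{x-1}$.

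**An almost conserved operator.–** Let $\varphi\in C^2$ vanish on $(-\infty,-A]$, with $\varphi,\varphi',\varphi''$ bounded. Put $f(y)=\varphi((y-\bar Y)/\ell)$, where $A\ell\le\mu n/2$. In frame $i$, dropping the index, set

$$\Phi=\sum_{o<x<n}f(Y_x)\,\hat p_x .$$

**Lemma 1.** *We have*

$$D\Phi=-\frac1r\sum_xf'(Y_{x+1})\,\hat T_x+\sum_xE_x+E_\partial,\qquad T_x=p_xs^z_{x+1}+\tfrac12\big(R_x^\dagger\mathbf s_xR_x\times\mathbf s_{x+1}\big)^z .$$

*Here $\|E_x\|\le C\ell^{-2}$, and $E_x$ commutes with $Y_{x+1}$ and vanishes where $Y_{x+1}<\bar Y-A\ell-1$. The term $E_\partial$ is bounded, commutes with $M$, and vanishes unless $|M|\ge\mu n/4$.*

*Proof.* Differentiating (4) in $u$ gives

$$\tfrac i2R_2^\dagger[P,q_2]R_2=-\tfrac i2R_1[P,q_1]R_1^\dagger+(q_2-q_1)/2r .$$

After conjugation by $U_{x-1}$, only the two bonds at $x$ fail to commute with $q_x$. By (4), the left one is $\frac12R_x^\dagger(P_{x-1,x}-q_x/r)R_x$. Hence

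$$D\hat q_x=\hat J_x-\hat J_{x-1},\qquad J_x=\frac{\mathbf S\cdot(\mathbf s_x\times\mathbf s_{x+1})}{r}+\frac{q_x}{2r}.\tag{5}$$

Write $\simeq$ for equality up to terms of type $E_x$ and $E_\partial$. Terms at the ends are of type $E_\partial$, because the height there is $\pm M+O(Kr)$. Taylor expansion of $Y_x=Y_{x+1}-2s^z_{x+1}$ gives $Df(Y_x)\simeq-2f'(Y_{x+1})j_x$. Summing (5) by parts,

$$D\Phi\simeq2\sum_xf'(Y_{x+1})\,\hat O_x,\qquad O_x=s^z_{x+1}J_x-j_xp_x .$$

Since $D\Phi$ is Hermitian and $\hat O_x$ commutes with $Y_{x+1}$, we may take Hermitian parts. The relation $\{s^a,s^b\}=\delta_{ab}/2$ gives

$$\mathrm{Re}\,O_x=\frac{(\mathbf S\times\mathbf s_x)^z-\big((\mathbf S+\mathbf s_x)\times\mathbf s_{x+1}\big)^z}{4r}+\frac{q_xs^z_{x+1}}{2r}.$$

Now use $\mathbf S+\mathbf s_x=R_x^\dagger(\mathbf S+\mathbf s_x)R_x$. With $W_x=(\mathbf S\times\mathbf s_x)^z/4r$, which is bounded, this yields

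$$\mathrm{Re}\,\hat O_x=\hat W_x-\hat W_{x+1}+\frac{s^z_{x+1}}{4r}-\frac{\hat T_x}{2r}.$$

The $W$ terms contribute $\simeq0$ after another summation by parts. So does the third term, since $2f'(Y_{x+1})s^z_{x+1}\simeq f(Y_{x+1})-f(Y_x)$ telescopes. ∎

**Counting and entropy.–** Let $\omega$ be the state at any time. The heights commute, so they have a joint distribution in $\omega$.

**Lemma 2.** *For $y\ge\sqrt n$ and a suitable constant $C_1$, each of these events has probability at most $Ce^{-cy^2/n}$:*

- (a) *$|M|\ge Kr+y$;*
- (b) *$Y^*\ge\bar Y+y$;*
- (c) *two sites at distance at least $C_1y$ both have height at least $\bar Y-y$;*
- (d) *for $K=1$, some site with $|x|\ge C_1\sqrt{ny}$ has height at least $\bar Y-y$.*

*The bound for (c) also holds with $F\omega F^\dagger$ in place of $\omega$, if $\|F\|\le1$.*

*Proof.* We may assume $y\le Cn$. Part (a) is Hoeffding's inequality for the conserved $M$. Since $\omega$ has the spectrum of $\omega^{(0)}$, Hoeffding's inequality also gives, for any projector $\Pi$,

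$$\mathrm{tr}(\Pi F\omega F^\dagger)\le e^{\beta(\bar Y+y/2)}\,\mathrm{tr}\,\Pi/Z+Ce^{-cy^2/n}.$$

We bound $\mathrm{tr}\,\Pi$ by the exponential Markov inequality. For (b), (c) and (d) respectively, use

$$\mathrm{tr}\,e^{\beta Y_x}=Z,\qquad \mathrm{tr}\,e^{\beta(Y_x+Y_{x'})/2}=\frac{Z}{\cosh(\beta/2)^{|x-x'|}},\qquad \mathrm{tr}\,e^{\beta Y_x-\gamma M}\le Ze^{-\gamma\mu x+\gamma^2n/4+|\gamma|r}.$$

In (d), take $\gamma=2\mu x/n$ and restrict to $|M|\le2y$ using (a). Summing over sites costs a factor $O(n^2)$, which is absorbed because $y\ge\sqrt n$. ∎

Integrating the tails in (b) and (c) gives

$$\langle(Y^*-\bar Y)_+\rangle\le C\sqrt n,\qquad \big\langle\#\{x:Y_x\ge\bar Y-y\}\big\rangle\le Cy\quad(y\ge\sqrt n).\tag{6}$$

Let $\mathcal S$ denote quantum relative entropy. We use the standard entropy inequality $\langle F\rangle_\sigma\le\mathcal S(\sigma\|\sigma_0)+\ln\mathrm{tr}\,\sigma_0e^F$.

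**Lemma 3.** *Let $\sigma_0$ be a carrier state tensored with single-site states $\rho_x$. Let $\|O_x\|\le C$, and let $O_x^{\rm eq}$ be the average of $O_x$ over $\rho_x\otimes\rho_{x+1}$. For every state $\sigma$ and every set of sites $I$,*

$$\sum_{x\in I}\big|\langle\hat O_x-\hat O^{\rm eq}_x\rangle_\sigma\big|\le C\sqrt{|I|\,\mathcal S(\sigma\|\sigma_0)}.$$

*Proof.* Let $\sigma_{\le x}$ be the marginal on the carriers and the sites up to $x$. The numbers $\mathcal S_x=\mathcal S(\sigma_{\le x}\|\sigma_{<x}\otimes\rho_x)$ sum to at most $\mathcal S(\sigma\|\sigma_0)$. Since $U_{x-1}$ does not act on sites $x,x+1$, Pinsker's inequality bounds the term $x$ by $C(\sqrt{\mathcal S_x}+\sqrt{\mathcal S_{x+1}})$. Apply Cauchy–Schwarz. ∎

## Supplementary Note 1 – Upper bounds

Put $\lambda=\sqrt{t\ln t}$, $K=1$ and $r=\lceil\sqrt{t/\ln t}\,\rceil$. Then $r\ln r$ and $n/r$ are $O(\lambda)$. Take $A=1$ and $\varphi\ge0$ with $\varphi(0)=1$. Let $A_0\lambda\le\ell\le c_0n$, with $A_0$ large and $c_0$ small. Let $\psi_\tau$ purify the state at time $\tau$, and set

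$$w_x=f(\bar Y-\mu|x|),\qquad \bar\Phi=\frac\mu2\sum_xw_x\ge c\ell .$$

**Initial value.–** We show that

$$\|(\Phi-\bar\Phi)\psi_0\|\le C\lambda.\tag{7}$$

Initially $Y_x$ has mean $\bar Y-\mu|x|$ and sub-Gaussian fluctuations of size $\sqrt n$. Replacing $f(Y_x)$ by $w_x$ therefore costs $C\sqrt n$ in total. Let $\bar s_x=\pm\mu/2$ be the initial mean of $s_x^z$, and let $a_x=\hat S^z_x/r$. Then

$$\hat p_x=\bar s_xa_x+\frac1{4r}+\frac{\hat{\mathbf S}_x\cdot(\mathbf s_x-\bar s_x\mathbf e_z)}{r}.$$

The last terms give mutually orthogonal vectors and contribute $C\sqrt\ell$. The constant contributes $C\ell/r$. For $x\le0$ the carrier remains in its initial state, so $\|(1-a_x)\psi_0\|\le C/r$.

It remains to bound $\sum_{x>0}w_x(1+a_x)$. By $U(1)$ symmetry, the two-point functions of $a_x$ are those of a classical birth–death chain for $d$. Its transition probabilities are

$$\mathbb P(d\to d+1)=\tfrac{1+\mu}2\,g(d),\qquad \mathbb P(d\to d-1)=\tfrac{1-\mu}2\,g(d-1),\qquad g(d)=\frac{(d+1)(2r-1-d)}{2r^2}.$$

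Put $e=2r-1-d$, so that $1+a=(e+\frac12)/r$. The function $2r^2\sum_{k=1}^d1/k$ has drift at least $\mu e-1$. Hence, from any starting point,

$$\mathbb E\sum_{x=1}^ne_x\le\frac{2r^2(1+\ln2r)+n}{\mu}.$$

By the Markov property, the second moment of this sum is at most twice the square of the bound. The remaining term thus has norm at most $C(r\ln r+n/r)$, which proves (7).

**Time derivative.–** Let $\chi_x$ project on $Y_{x+1}\ge\bar Y-2\ell$. By Lemma 1,

$$D\Phi-E_\partial=\sum_xF_x,\qquad F_x=\chi_xF_x\chi_x,\qquad \|F_x\|\le\frac{C}{r\ell}.$$

Expand $\|\sum_xF_x\psi_\tau\|^2$ over pairs $x,x'$.

- Pairs with $|x-x'|\le2C_1\ell$ contribute at most $C(r\ell)^{-2}\,\ell\sum_x\langle\chi_x\rangle\le Cr^{-2}$, by (6).
- Each other pair contributes at most $\|F_x\|\,\|\chi_x\chi_{x'}F_{x'}\psi_\tau\|$. By Lemma 2(c) this is $O((r\ell n)^{-2})$ when $A_0$ is large.

The term $E_\partial\psi_\tau$ is exponentially small by Lemma 2(a). Thus $\|(D\Phi)\psi_\tau\|\le C/r$, and with (7),

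$$\|(\Phi-\bar\Phi)\psi_t\|\le C\lambda+Ct/r\le C\lambda .$$

**Conclusion.–** The projector $\Pi$ on $Y^*<\bar Y-\ell$ satisfies $\Pi\Phi=0$. Hence $\bar\Phi\|\Pi\psi_t\|\le C\lambda$, that is,

$$\mathbb P_t(Y^*<\bar Y-\ell)\le C\lambda^2/\ell^2 .$$

Combine this with Lemma 2(d). With probability at least $1-C\lambda^2/\ell^2$, some site with $|x|\le C_1\sqrt{n\ell}\le t$ has height at least $\bar Y-\ell$. On that event $Y_0\ge\bar Y-\ell-C_1\sqrt{n\ell}$.

Now integrate over $\ell$. Heights are $O(n)$, so the range $\ell>c_0n$ adds only $O(\lambda^2/n)$. We obtain $m(t)\le C\lambda$ and $\Delta s(t)\le C\sqrt{n\lambda}$, the upper bounds in (2) and (3). ∎

## Supplementary Note 2 – Lower bound

**Lemma 4.** *There is $c_1>0$ with the following property. In the state $\omega^{(0)}$, pass $K\le c_1\ln r$ carriers through all sites up to $x$, where $0\le x\le c_1r\ln r$. Then every carrier has $\langle d_i\rangle\le C\sqrt r$.*

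*Proof.* Passing the sites $x\le0$ leaves $\omega^{(0)}$ unchanged, so $\langle d_i\rangle\le C$ at $x=0$. Consider the next site, which is diagonal and independent of the carriers. Let $\psi$ purify the state before this step, and put $\alpha_i^2=\langle d_i+1\rangle_\psi$.

Write $R_i=R^0+N_i$, where $R^0=(1-2is^z)/(1-i)$ is unitary and

$$N_i=\frac{-i}{(1-i)r}\Big[-(2d_i+1)s^z+\tfrac12+S_i^+s^-+S_i^-s^+\Big].$$

Since $S^\pm S^\mp\le2r(d+1)$ and $d<2r$, we have $N_i^\dagger N_i\le C(d_i+1)/r$. Telescoping shows that $\psi_i=R_{i-1}\cdots R_1\psi$ is within $Cr^{-1/2}\sum_{j<i}\alpha_j$ of $(R^0)^{i-1}\psi$. In the latter vector $\langle S_i^+s^-\rangle=0$. Therefore

$$|\langle S_i^+s^-\rangle_{\psi_i}|\le C\alpha_i\sum_{j<i}\alpha_j .$$

By conservation of $S_i^z+s^z$, the increase of $\alpha_i^2$ is

$$\langle R_i^\dagger s^zR_i-s^z\rangle_{\psi_i}\le\frac Cr\Big(\alpha_i^2+|\langle S_i^+s^-\rangle_{\psi_i}|\Big)\le\frac Cr\,\alpha_i\sum_{j\le i}\alpha_j .$$

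Thus $\sum_i4^{-i}\alpha_i^2$ grows by at most a factor $1+C/r$ per site. This gives $\alpha_i^2\le C4^Ke^{Cx/r}\le C\sqrt r$ for small $c_1$. ∎

**Parameters.–** We choose, in this order, $A$ large, $T$ large, $\delta$ small and $\varepsilon$ small. We put $\eta=\sqrt\varepsilon$ and then let $t\to\infty$. Set

$$L=c_1r\ln r,\qquad K=\lfloor\delta L/r\rfloor,\qquad t_*=2rL/\mu,$$

with $r$ the largest integer for which $Tt_*\le t$. Then $L$ is of order $\sqrt{t\ln t}$ and $\sqrt n=o(L)$.

Take $\ell=L$. Choose $\varphi\ge0$ equal to $e^z$ on $[1-A,0]$, with $\varphi\le e^z$ and $|\varphi'-\varphi|\le Ce^{-A}$ for $z\le0$. The bounds on $\varphi,\varphi',\varphi''$ can be taken independent of $A$.

Suppose, for a contradiction, that $t^{-1}\int_0^tm\le\varepsilon L$. Put $\kappa(\tau)=(2m(\tau)+C\sqrt n)/L$. By (6), for large $C$,

$$\langle|Y^*-\bar Y|\rangle_\tau+\ln(20n)\le\kappa(\tau)L .$$

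The average of $\kappa$ over $[0,Tt_*]$ is at most $5\varepsilon$. We ignore the event $|M|\ge\mu n/4$, which has probability $O(e^{-cn})$. Outside it, all sites of height $\bar Y-O(L)$ are at distance of order $n$ from the ends.

**Locating the wall.–** Consider a projective measurement of a function of the heights, with at most $4n$ outcomes $\nu$, each specifying a site $X$. Let $\pi_\nu$ be the probabilities and $\omega_\nu$ the resulting states. The measurement lowers the average von Neumann entropy by at most $\ln4n$. The entropy of $\omega$ is $\ln Z-\beta\bar Y$. Therefore

$$\bar{\mathcal S}:=\sum_\nu\pi_\nu\,\mathcal S(\omega_\nu\|\omega^{(X)})\le\beta\langle\bar Y-Y_X\rangle+\ln4n.\tag{8}$$

Define

$$\xi_X=\max_x\Big(\big|Y_x-Y_X+\mu|x-X|\big|-\eta|x-X|\Big).$$

The maximal form of Hoeffding's inequality gives $\mathrm{tr}\,\omega^{(X)}e^{\eta\xi_X}\le5$. Apply (8) and the entropy inequality with $X=x_*$, the first maximiser of $Y_x$. For $\zeta=\xi_{x_*}+|Y^*-\bar Y|$ we obtain

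$$\big|Y_x-\bar Y+\mu|x-x_*|\big|\le\zeta+\eta|x-x_*|\ \text{ for all }x,\qquad \langle\zeta\rangle\le C\kappa L/\eta.\tag{9}$$

Measuring $x_*$ would disturb $\Phi$, so we use a different measurement. Let $x_+$ be the last site of height at least $\bar Y-(A+1)L$, and put $X=x_+-\lfloor(A+1)L/\mu\rfloor$. If there is no such site, record this fact and put $X=x_*$. In that case $\zeta\ge L$, so these outcomes have total probability at most $C\kappa/\eta$.

This measurement preserves the expectation of every bulk term of $\Phi$ and $D\Phi$, in every frame. Indeed, pulled back to the original frame, the term labelled $x$ commutes with all $Y_y$ for $y>x$. It also vanishes unless $Y_{x+1}\ge\bar Y-(A+1)L$, because a change of frame shifts heights by at most $2Kr\le L/2$. It therefore commutes with each projector of the measurement.

By (9), $|X-x_*|\le C_A(\zeta+\eta L)$. Neighbouring heights differ by one, so (8) gives

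$$\bar{\mathcal S}\le C_A(\eta+\kappa/\eta)L.\tag{10}$$

**An equation for the carriers.–** Put

$$w_x=\varphi(-\mu|x-X|/L),\qquad \Omega=\frac1L\sum_{k>0}\varphi(-\mu k/L),\qquad \varrho=\delta+\eta+\kappa/\eta .$$

For carrier $i$ and outcome $\nu$, let $a_x=\langle\hat S^z_{i,x}\rangle_\nu/r\in[-1,1]$. Measure the misalignment to the left and to the right of the wall by

$$b_i^-=\frac1L\sum_\nu\pi_\nu\sum_{x\le X}w_x(1-a_x),\qquad b_i^+=\frac1L\sum_\nu\pi_\nu\sum_{x>X}w_x(1+a_x).$$

We evaluate $\langle\Phi_i\rangle$ and $\langle D\Phi_i\rangle$ in three steps.

1. Replace $f(Y_x^{(i)})$ and $Lf'(Y^{(i)}_{x+1})$ by $w_x$. By (9), only $O_A(L+\zeta)$ sites matter. Each argument of $\varphi$ changes by $O_A(\zeta/L+\eta+\delta)$, and $\varphi,\varphi'$ are bounded and Lipschitz. The summed error is therefore $C_A\varrho L$. Replacing $\varphi'$ by $\varphi$ adds $Ce^{-A}L$.

2. Apply Lemma 3 in frame $i$, with reference state $e^{\beta Y_X^{(i)}}/Z$. The average relative entropy is at most $\bar{\mathcal S}+2\beta Kr\le C_A\varrho L$, so the error is $C_A\sqrt\varrho\,L$. For $x\ne X$,
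$$p_x^{\rm eq}=\pm\frac\mu2\frac{S^z}r+O(1/r),\qquad T_x^{\rm eq}=\frac{\mu^2}4\frac{S^z}r+O(1/r),$$
with the upper sign on the left of $X$.

3. By (6), the remainders in Lemma 1 total $O_A(1/L)=o(1/r)$.

Put $G_i=2\Omega-2\langle\Phi_i\rangle/\mu L$. The three steps give

$$G_i=b_i^++b_i^-+O(\mathcal R),\qquad t_*\dot G_i=b_i^+-b_i^-+O(\mathcal R)=G_i-2b_i^-+O(\mathcal R),\tag{11}$$

where $\mathcal R=e^{-A}+C_A(\varrho+\sqrt\varrho)+o(1)$. Also $|G_i|\le CA$ at all times, by (6).

At $\tau=0$ the first relation holds directly in $\omega^{(0)}$, with $X=0$ and no measurement. Lemma 4 gives $a_x\ge0$ for $0<x\le L$, where $w_x\ge1/e$. Hence $G_i(0)\ge1/3$.

Solving (11) in the variable $v=\tau/t_*$ gives

$$G_i(0)=e^{-T}G_i(Tt_*)+\int_0^Te^{-v}\big(2b_i^-+O(\mathcal R)\big)\,dv .$$

Moreover, $\int_0^Te^{-v}\varrho\,dv\le\delta+(1+5T)\sqrt\varepsilon$. With the parameters chosen in the stated order, we conclude that

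$$\int_0^Te^{-v}\,b_i^-\,dv\ge\frac18\qquad\text{for every }i\le K.\tag{12}$$

**Conclusion.–** For $x\le X$, passing all carriers through the sites before $x$ preserves $\omega^{(X)}$, and hence the relative entropy. In $\omega^{(X)}$ the $d_i$ are independent and $\langle e^{\beta d_i/2}\rangle\le C$. The entropy inequality therefore bounds the total carrier deficit at $x$:

$$\sum_i\langle d_i\rangle_\nu\le C\big(K+\mathcal S(\omega_\nu\|\omega^{(X)})\big).$$

Since $1-a_x=(\langle d_i\rangle_\nu+\frac12)/r$, this gives $\sum_ib_i^-\le C(K+\bar{\mathcal S})/r$. With (10) and (12),

$$\frac K8\le\frac{CK}r+C_A(1+5T)\sqrt\varepsilon\,\frac Lr .$$

As $K\sim\delta L/r$, this is false for small $\varepsilon$ and large $t$. Hence $t^{-1}\int_0^tm>\varepsilon L\ge c\sqrt{t\ln t}$. Since $\Delta s\ge m$ by (1), both lower bounds follow. ∎
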